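\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
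\newcommand{\Res}{\operatorname{Res}}
\newcommand{\grad}{\operatorname{grad}}

\title{Associated varieties of vertex operator superalgebras\\ and nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple self-dual quasi-lisse vertex operator superalgebra of CFT type whose reduced $C_2$-algebra is generated in weight one. In this paper, we prove that the associated variety of $V$ is the closure of a single nilpotent orbit. This establishes the irreducibility conjecture of Arakawa and Moreau for all simple affine vertex algebras and superalgebras, at every level. For a simple Lie algebra $\g$ and an arbitrary level $k$, we also show that the nilpotent part of the associated variety of $L_k(\g)$ is irreducible and, for noncritical $k$, that every component of this variety is the closure of a decomposition class. The proof of irreducibility pairs two Whittaker vectors and reduces the resulting correlation functions modulo a prime.
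\end{abstract}

\section{Introduction}

Let $V$ be a vertex operator superalgebra. Two algebras introduced in \cite{Z} govern much of its representation theory: the associative algebra $A(V)$ and the Poisson algebra $R_V=V/C_2(V)$. The reduced spectrum $X_V$ of $R_V$ is the \emph{associated variety} of $V$ \cite{A1}. Both algebras have been studied in orbifold theory. The twisted associative algebras of a tensor power of $V$ were determined in \cite{DXY}, as a step towards the Zhu algebra of the fixed point subalgebra. On the Poisson side, Riesen \cite{R} has shown that $X_{V^\Gamma}=X_V/\Gamma$ for a simple strongly finitely generated vertex operator algebra of CFT type and a finite automorphism group $\Gamma$. What remains to be understood is $X_V$ itself.

If $R_V$ is finitely generated and $X_V$ has finitely many symplectic leaves, then $V$ is called \emph{quasi-lisse} \cite{AK}. Arakawa and Moreau conjectured that the associated variety of a simple quasi-lisse vertex operator algebra is irreducible \cite{AM2}; see also \cite{AM3,A3}. The motivating case is the simple affine vertex algebra $L_k(\g)$, which is quasi-lisse exactly when $X_{L_k(\g)}$ lies in the nilpotent cone. Here the conjecture says that $X_{L_k(\g)}$ is then the closure of one nilpotent orbit. It is the affine analogue of the irreducibility theorem for primitive ideals of $U(\g)$ \cite{BB,Jo,Gi}. The conjecture has been confirmed in families where $X_{L_k(\g)}$ can be computed, notably at admissible levels \cite{A2} and at certain negative integer levels \cite{AM1,AM2}. A conjectural formula for $X_{L_k(\g)}$ in simply laced types at integer levels above the critical one was proposed in \cite{SYZ}.

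Our goal in this paper is to prove irreducibility without computing the variety. We show that \emph{if $V$ is simple, self-dual and quasi-lisse, and $\C[X_V]$ is generated in weight one, then $X_V$ is the closure of a nilpotent orbit} (Theorem \ref{main}). The algebra $V$ may have further generators of any weight and parity. In particular the conjecture holds for $L_k(\fa)$, for every finite dimensional Lie superalgebra $\fa$ and every level. We also obtain two results on $L_k(\g)$ which do not assume that it is quasi-lisse: the nilpotent part of its variety is irreducible, and at noncritical level each component is the closure of a decomposition class (Theorems \ref{nilpart} and \ref{classes}). We do not prove the conjecture when $\C[X_V]$ needs generators of higher weight, as it does for most $W$-algebras.

The idea is as follows. Two points $x,y\in X_V$ define two Whittaker vectors, as in \cite{Ga}. Self-duality allows us to pair them, and the resulting correlation functions form a finitely generated module over the enveloping algebra of a finite dimensional Lie algebra. Modulo a suitable prime this module has a $p$-character, which is a rational curve in $\g$ joining the direction of $x$ to that of $y$. A generic point of this curve produces a nilpotent orbit in $X_V$ lying above both $x$ and $y$. The use of $p$-characters to study associated varieties in characteristic zero is modelled on the finite dimensional theory \cite{P}, and the $p$-center of an affine vertex algebra was studied in \cite{AW}. The square root estimate in Proposition \ref{support} is of the kind used in \cite{GN}.

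The paper is organized as follows: In Section 2, we fix notation and collect what we need on associated varieties and nilpotent orbits. In Section 3, we reduce $V$ modulo a prime and compare its $p$-characters with $X_V$. In Section 4, we construct a $p$-character from two nilpotent orbits, prove the main theorems, and apply them to affine vertex algebras and their orbifolds.

\section{Basics}

In this section we set up our conventions and prove two lemmas on Lie algebras.

A vertex operator superalgebra $V=V_{\bar0}\oplus V_{\bar1}$ will always be of \emph{CFT type}, that is, $V=\bigoplus_{n\in\frac12\Z_{\ge0}}V_n$ with $V_0=\C\one$ and $\dim V_n<\infty$. We impose no relation between weight and parity. We write $Y(a,z)=\sum_na_nz^{-n-1}$. The conformal vector is used only through $L(-1),L(0),L(1)$. So our arguments apply equally to quasi-vertex operator superalgebras in the sense of \cite{FHL}, and we include these. A vector is \emph{quasi-primary} if it is killed by $L(1)$.

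\begin{definition}
We call $V$ \emph{self-dual} if $L(1)V_1=0$ and $V$ has a nondegenerate invariant bilinear form $(\cdot,\cdot)$, normalized by $(\one,\one)=1$.
\end{definition}

For such a form, vectors of different weights or parities are orthogonal, and
\begin{equation}\label{adjoint}
(a_nv,v')=\epsilon\,(v,a_{2\wt a-2-n}v')
\end{equation}
for homogeneous quasi-primary $a$. Here $\epsilon\ne0$ depends only on $\wt a$ and the parities, and $\epsilon=-1$ if $a$ is even of weight one. The condition $L(1)V_1=0$ also implies that $V$ is spanned by the vectors $L(-1)^ja$ with $a$ quasi-primary.

\begin{remark}\label{affineselfdual}
A simple $V$ with $L(1)V_1=0$ is self-dual; see \cite{L1,Ro,KMP}. This applies to the simple graded quotient $L_k(\fa)$ of the affine vertex superalgebra of any finite dimensional Lie superalgebra $\fa$, for any even supersymmetric invariant form $k$ on $\fa$.
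\end{remark}

Set $C_2(V)=\operatorname{span}\{a_{-2}b\mid a,b\in V\}$. Then $R_V=V/C_2(V)$ is a graded Poisson superalgebra, with product induced by $a_{-1}b$ and bracket induced by $a_0b$. Homogeneous vectors of positive weight strongly generate $V$ if and only if their images generate $R_V$ \cite{L2}.

\begin{definition}
Suppose that $R_V$ is finitely generated. The \emph{associated variety} $X_V$ is the affine Poisson variety whose coordinate ring $\C[X_V]$ is $R_V$ modulo its nilradical. We call $V$ \emph{quasi-lisse} if moreover $X_V$ has finitely many symplectic leaves.
\end{definition}

For a semisimple Lie algebra $\g$, we denote by $G$ the simply connected group, by $\fh$ a Cartan subalgebra, and by $\cN$ the nilpotent cone. We identify $\g$ with $\g^*$ through the Killing form $\kappa$. The next lemma is a variant, for possibly reducible varieties, of part of the main result of \cite{N}.

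\begin{lemma}\label{levi}
Let $\fa=\g\ltimes\mathfrak r$ be a Levi decomposition of a finite dimensional Lie algebra. Let $X\subset\fa^*$ be a closed cone which is a union of finitely many coadjoint orbits. Then $X\subset\cN\subset\g^*=\mathfrak r^\perp$.
\end{lemma}

\begin{proof}
The group $\C^*$ permutes the finitely many orbits, so it preserves each of them. Hence $x\in\fa\cdot x$ for $x\in X$. If $\mathfrak r=0$, this says that $x$ is nilpotent.

Otherwise choose a nonzero abelian ideal $\fb$. By induction on $\dim\fa$ we have $X\cap\fb^\perp\subset\cN$. Suppose that some $x\in X$ has restriction $\beta\ne0$ to $\fb$, and let $\fa_\beta$ be the stabilizer of $\beta$. Then $\exp(\fb)x=x+\fa_\beta^\perp$. Since $X$ is a closed cone, $\fa_\beta^\perp\subset X\cap\fb^\perp\subset\cN$. Thus $\mathfrak r\subset\fa_\beta$, and the subspace $\g_\beta^\perp$ of $\g$ consists of nilpotent elements.

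As $x\in\fa\cdot x$, there is $s\in\g$ with $s\cdot\beta=\beta$, and we may take $s$ semisimple. It normalizes $\g_\beta$ and does not lie in it. So there is $y\in\g_\beta^\perp$ with $[s,y]=0$ and $\kappa(s,y)\ne0$. This is impossible for nilpotent $y$. Hence $X\subset\fb^\perp$, and the lemma follows.
\end{proof}

Fix a finite set $\mathcal E$ of representatives of the nilpotent orbits of $\g$. For $e\in\mathcal E$ fix an $\mathfrak{sl}_2$-triple $(e,h,f)$, arranged so that $h\in\fh$. For $e=0$ we take $h=f=0$. Write $e\le e'$ if $e\in\overline{Ge'}$. The action map
\begin{equation}\label{slice}
G\times(e+\g^f)\longrightarrow\g
\end{equation}
is smooth \cite{Sl}, so its image $U_e$ is open. The eigenvalues of $\ad h$ on $\g^f$ are nonpositive. Hence $t^{-2}\Ad(t^h)$ preserves $e+\g^f$ and contracts it to $e$ as $t\to\infty$. In particular $U_e$ is stable under $\C^*$. The following is a form of a result of \cite{BK}.

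\begin{lemma}\label{opens}
For $e_1,e_2\in\mathcal E$ we have $U_{e_1}\cap U_{e_2}=\bigcup_{e\ge e_1,\,e\ge e_2}U_e$.
\end{lemma}

\begin{proof}
For $v\in\g$ put $K(v)=\overline{\C^*Gv}\cap\cN$. By the preceding remarks, $v\in U_e$ if and only if $e\in K(v)$. So it suffices to show that $K(v)$ is irreducible, since it is then the closure of one orbit.

Let $v=s+n$ be the Jordan decomposition. We may assume $s\ne0$. Let $L$ be the centralizer of $s$, and $Q$ a parabolic subgroup with Levi factor $L$, whose Lie algebra has nilradical $\mathfrak u$. For $t\ne0$, the $Q$-orbit of $tv$ is $ts+Ln+\mathfrak u$. Since $G/Q$ is complete, $\overline{\C^*Gv}=G(\C s+\overline{Ln}+\mathfrak u)$. The nilpotent elements of this set form the irreducible set $G(\overline{Ln}+\mathfrak u)$.
\end{proof}

\section{The reduction modulo a prime}

In this section we construct an integral form of $V$ and show that the $p$-characters of its reduction are controlled by $X_V$. Until the end of Subsection 4.1 we assume:
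\begin{itemize}
\item[(H)] $V$ is self-dual, $R_V$ is finitely generated, and $\C[X_V]$ is generated by the image of a semisimple Lie subalgebra $\g$ of the even part of $V_1$.
\end{itemize}
Thus $X_V$ is a closed $G$-stable cone in $\g^*=\g$. For $u,v\in\g$ we write $u_1v=\langle u,v\rangle\one$.

Let $\mathcal B$ be a Chevalley basis of $\g$, with root vectors $e_\alpha$ and $h_\alpha=[e_\alpha,e_{-\alpha}]$. By (H), we can enlarge $\mathcal B$ to a finite set $\mathcal A$ of strong generators such that the elements of $\mathcal A\setminus\mathcal B$ are nilpotent in $R_V$. We choose them homogeneous for weight, parity and $\fh$. Since $L(-1)V\subset C_2(V)$, we may also choose them quasi-primary.

For each $e\in\mathcal E$ with $e\notin X_V$, fix a homogeneous polynomial $P_e\in S(\g)$ such that
\begin{equation}\label{Pe}
P_e|_{X_V}=0,\qquad P_e(e)=1,\qquad h\cdot P_e=-2(\deg P_e)P_e .
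\end{equation}
The last condition can be imposed because the ideal of $X_V$ is $h$-stable, and the other $h$-components of a homogeneous polynomial vanish at $e$.

A \emph{monomial} is a vector $a^1_{-n_1}\cdots a^l_{-n_l}\one$ with $a^i\in\mathcal A$ and $n_i\ge1$. Its \emph{length} is $l$ and its \emph{degree} is $\sum_i\wt a^i$. For a subring $\Lambda\subset\C$, let $V_\Lambda$ be the $\Lambda$-span of the monomials, and $E_dV_\Lambda$ the span of those of degree at most $d$. Put
\[
\gr V_\Lambda=\bigoplus_dE_dV_\Lambda/E_{d-1/2}V_\Lambda .
\]
The module $V_\Lambda$ is graded by conformal weight and by the weight lattice of $\g$. We say that a statement holds \emph{for large $\Lambda$} if it holds for all finitely generated subrings of $\C$ containing a suitable one. The filtration $E$ and part (1) below are integral versions of those in \cite{L2}.

\begin{lemma}\label{integral}
There is an integer $M\ge2$ such that for large $\Lambda$ we have $\frac12\in\Lambda$ and the following.

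(1) $V_\Lambda$ is closed under all products $v_nv'$. The operators $a_{-n}$, $a\in\mathcal A$, $n\ge1$, supercommute on $\gr V_\Lambda$, which is therefore a supercommutative algebra generated by their symbols $\bar a_{-n}$.

(2) In $(\gr V_\Lambda)[[z]]$ we have $(\sum_{n\ge1}\bar a_{-n}z^{n-1})^M=0$ for $a\in\mathcal A\setminus\mathcal B$. Each $P_e$ has coefficients in $\Lambda$, and its image under $u\mapsto\bar u_{-1}$ has vanishing $M$-th power.

(3) The operators $(e_\alpha)_n^j/j!$ with $n,j\ge0$ preserve $V_\Lambda$.
\end{lemma}

\begin{proof}
(1) Choose $\Lambda$ so that the finitely many nonzero vectors $a_jb$, with $a,b\in\mathcal A$ and $j\ge0$, lie in $V_\Lambda$. For weight reasons they lie in $E_{\wt a+\wt b-1}$. We prove by induction on $c+d$ that
\[
a_nE_d\subset E_{c+d-1}\quad(a\in\mathcal A,\ \wt a=c,\ n\ge0),\qquad
v_nE_d\subset E_{c+d}\quad(v\in E_c,\ n\in\Z).
\]
The first inclusion follows from the induction hypothesis and the formula $[a_n,b_m]=\sum_j\binom nj(a_jb)_{n+m-j}$. For the second write $v=a_{-m}v'$. Then $v_n$ is an integral combination of the operators $a_{-m-j}v'_{n+j}$ and $v'_{n-m-j}a_j$ with $j\ge0$, so the first inclusion and the induction hypothesis apply. The commutator formula now gives supercommutativity.

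(2) By the second inclusion, a vector of weight $d$ in $C_2(V)$ lies in $E_{d-1}V_\Lambda$ for large $\Lambda$. Since $a$ and $P_e$ are nilpotent in $R_V$, this gives $\bar a_{-1}^M=0$ and the assertion on $P_e$. We have
\[
e^{zL(-1)}a_{-n}e^{-zL(-1)}=\sum_{j\ge0}\binom{n+j-1}{j}z^ja_{-n-j}.
\]
So $e^{zL(-1)}$ induces an algebra homomorphism $\gr V_\Lambda\to(\gr V_\Lambda)[[z]]$, which we apply to $\bar a_{-1}^M=0$.

(3) Write $u=e_\alpha$. The operators $u_i$, $i\ge0$, commute, and
\[
e^{tu_n}Y(a,z)e^{-tu_n}=Y\Big(\prod_{i=0}^n\exp\big(t\tbinom niz^{n-i}u_i\big)a,z\Big).
\]
Only finitely many of the vectors $\prod_i(u_i^{j_i}/j_i!)\,a$ with $a\in\mathcal A$ are nonzero, so they lie in $V_\Lambda$ for large $\Lambda$. As $e^{tu_n}\one=\one$, part (1) shows that $e^{tu_n}$ maps every monomial into $V_\Lambda[t]$.
\end{proof}

We regard $G$ as a Chevalley group scheme. For large $\Lambda$ the form $\kappa$ is unimodular on $\g_\Lambda=\Lambda\mathcal B$, and the maps \eqref{slice} are defined and smooth over $\Lambda$. Their images are open subschemes, again denoted by $U_e$. The stability of $U_e$ under scaling and Lemma \ref{opens} are finitely many equalities of open sets, so for large $\Lambda$ they hold in every fiber. From now on $\Lambda$ has all these properties.

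Fix a prime $p\ge M$ and a ring homomorphism $\Lambda\to\F_p$. It will matter that the target is the prime field. Let $\F$ be an algebraic closure of $\F_p$, and put $V_\F=V_\Lambda\otimes_\Lambda\F$, with the induced filtration. The Lie algebra
\[
\hat\g=\g_\F[w,w^{-1}]\oplus\F K,\qquad [u_n,v_m]=[u,v]_{n+m}+n\delta_{n+m,0}\langle u,v\rangle K,
\]
where $u_n=uw^n$, acts on $V_\F$ with $K=1$. Its center is $\F K$.

The Lie algebra $\g_\F$ is restricted, with $e_\alpha^{[p]}=0$ and $h_\alpha^{[p]}=h_\alpha$. Invariance of $\langle\cdot,\cdot\rangle$ gives $(\ad u_n)^p=\ad (u^{[p]})_{np}$ for $u\in\mathcal B$. By Jacobson's theorem \cite[Chapter V]{Ja}, $\hat\g$ has a unique $p$-mapping with $(u_n)^{[p]}=(u^{[p]})_{np}$ for $u\in\mathcal B$ and $K^{[p]}=K$. For $\xi\in\hat\g$ define an operator on $V_\F$ by
\[
\zeta(\xi)=\xi^p-\xi^{[p]}.
\]
These operators commute with $\hat\g$. The map $\zeta$ is additive, $\zeta(t\xi)=t^p\zeta(\xi)$, and $\zeta(K)=0$.

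\begin{definition}
An element $\gamma\in\g_\F[[w]]$ is a \emph{$p$-character} of $V_\F$ if there is a nonzero linear functional $\lambda$ on $V_\F$ such that
\begin{equation}\label{eigen}
\lambda(\zeta(\xi)v)=\big(\Res_w\kappa(\gamma,\xi)\big)^p\lambda(v)
\end{equation}
for all $v\in V_\F$ and $\xi\in w^{-1}\g_\F[w^{-1}]$.
\end{definition}

\begin{lemma}\label{gauge}
The set of $p$-characters of $V_\F$ is stable under the adjoint action of $G(\F[[w]])$.
\end{lemma}

\begin{proof}
For $t\in\F$ and $n\ge0$, Lemma \ref{integral} (3) defines an invertible operator $T=\exp(t(e_\alpha)_n)$ on $V_\F$. Conjugation by $T$ is given by an automorphism $\theta_t$ of $\hat\g$ lifting the adjoint action of the root element $x_\alpha(tw^n)$. We claim that $\theta_t$ preserves the $p$-mapping, so that
\begin{equation}\label{conj}
T\zeta(\xi)T^{-1}=\zeta(\theta_t\xi).
\end{equation}
It suffices to check this on $\xi=u_m$, where $u\in\mathcal B$ has weight $\beta$. The element $(\theta_t\xi)^{[p]}-\theta_t(\xi^{[p]})$ is central, is polynomial in $t$, and vanishes at $t=0$. For the grading of $\hat\g$ by the root lattice and by powers of $w$, its coefficient of $t^j$ has degree $(j\alpha+p\beta,\,jn+pm)$. So it is zero unless $\beta=-\alpha$ and $m=-n$.

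In the remaining case put $H=(h_\alpha)_0+n\langle e_\alpha,e_{-\alpha}\rangle K$. Since $n\langle e_\alpha,e_{-\alpha}\rangle\in\F_p$, we have $H^{[p]}=H$. Hence $(e_\alpha)_n$, $H$ and $(e_{-\alpha})_{-n}$ span a restricted subalgebra isomorphic to $\mathfrak{sl}_2$. It is $\theta_t$-stable and has zero center, so $\theta_t$ preserves its $p$-mapping. This proves the claim.

For $m\ge0$ we have $\zeta((e_\alpha)_m)=(e_\alpha)_m^p=0$ by Lemma \ref{integral} (3). Applying \eqref{conj} with $n=0$ and $t=1$ to $\xi=(e_{-\alpha})_m$ gives $\zeta((h_\alpha)_m)=0$ as well. Therefore \eqref{eigen} holds for every $\xi\in\hat\g$, where $K$ pairs to zero with $\gamma$. By \eqref{conj}, the functional $\lambda\circ T^{-1}$ satisfies \eqref{eigen} with $\Ad(x_\alpha(tw^n))\gamma$ in place of $\gamma$.

For a power series $q=\sum_nt_nw^n$, the product $\prod_n\exp(t_n(e_\alpha)_n)$ is finite on each vector and is invertible. Passing to the limit over truncations of $q$ shows that $\Ad(x_\alpha(q))\gamma$ is a $p$-character. Finally, the elements $x_\alpha(q)$ generate $G(\F[[w]])$, because $G$ is simply connected and $\F[[w]]$ is local.
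\end{proof}

\begin{proposition}\label{support}
Let $\gamma$ be a $p$-character of $V_\F$ and $e\in\mathcal E$. If $\gamma(0)\in U_e(\F)$, then $e\in X_V$.
\end{proposition}

\begin{proof}
Since \eqref{slice} is smooth, $\gamma$ lifts to an $\F[[w]]$-point of $G\times(e+\g^f)$. By Lemma \ref{gauge} we may assume that $\gamma\in e+\g^f_\F[[w]]$. Let $\lambda$ be as in \eqref{eigen}.

We use the integer gradings of $\g_\F$ and $V_\F$ obtained from the eigenvalues of $h$ over $\Lambda$, and speak of \emph{$h$-weights}. If $u\in\mathcal B$ has $h$-weight $j$, then $\zeta(u_{-n})$ has $h$-weight $pj$ and conformal weight $pn$. It raises degree by at most $p$, with symbol $\bar u_{-n}^p$. The components of $\gamma$ have $h$-weight at most $2$. Hence
\begin{equation}\label{vanish}
\lambda\circ\zeta(u_{-n})=0\quad\text{if } j<-2 .
\end{equation}

Call a monomial \emph{reduced} if each mode $a_{-n}$ occurs in it fewer than $p$ times. For $a\in\mathcal A\setminus\mathcal B$ we have $\bar a_{-n}^p=0$ in $\gr V_\F$. This is clear for odd $a$, and for even $a$ it follows by taking the $p$-th power of the series in Lemma \ref{integral} (2). By induction on $d$, the space $E_dV_\F$ is therefore spanned by vectors
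\begin{equation}\label{span}
\zeta(u^1_{-n_1})\cdots\zeta(u^l_{-n_l})\,v,\qquad u^i\in\mathcal B,\quad pl\le d,\quad v\text{ a reduced monomial}.
\end{equation}
Since $\mathcal A$ is finite, a reduced monomial of conformal weight at most $N$ has length $O(\sqrt N)$. So its $h$-weight is $O(\sqrt N)$ too.

Suppose that $e\notin X_V$. Let $D=\deg P_e$, and let $\Omega$ be the operator obtained from $P_e$ by substituting $\zeta(u_{-1})$ for each $u\in\mathcal B$. By \eqref{Pe}, a term of $P_e$ can be nonzero at $\gamma(0)$ only if all its factors have $h$-weight $-2$. Thus $P_e(\gamma(0))=P_e(e)=1$, and $\lambda\circ\Omega=\lambda$. The symbol of $\Omega$ in degree $pD$ is the $p$-th power of the image of $P_e$, which is zero by Lemma \ref{integral} (2). So $\Omega$ raises degree by at most $pD-\frac12$.

Choose a monomial $v_0$ with $\lambda(v_0)\ne0$. The vector $\Omega^Nv_0$ has conformal weight $pDN+O(1)$, has $h$-weight $-2pDN+O(1)$, and has degree at most $(pD-\frac12)N+O(1)$. Expand it in vectors \eqref{span} with the same conformal weight and $h$-weight. Since $\lambda(\Omega^Nv_0)\ne0$, one of these vectors is not killed by $\lambda$. By \eqref{vanish}, its $h$-weight is at least $-2pl-O(\sqrt N)$. Therefore
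\[
-2pDN\ \ge\ -2\big(pD-\tfrac12\big)N-O(\sqrt N),
\]
which is false for large $N$.
\end{proof}

\section{The irreducibility of associated varieties}

In Subsection 4.1 we construct a $p$-character from two nilpotent orbits in $X_V$. In Subsection 4.2 we deduce the irreducibility theorems, and in Subsection 4.3 we turn to affine vertex algebras.

\subsection{The correlation functions of two nilpotent orbits}

Fix $e_1,e_2\in\mathcal E\cap X_V$ and put $O_i=Ge_i$. Let $\phi_i:V\to\C[\overline{O_i}]$ be the composite of the projection to $R_V$ and restriction. It is graded and $\g$-equivariant, and
\begin{equation}\label{left}
\phi_i(a_{-1}v)=\phi_i(a)\phi_i(v),\qquad \phi_i(a_nv)=0\quad(n\le-2).
\end{equation}
The algebra $\cO=\C[\overline{O_1}]\otimes\C[\overline{O_2}]=\bigoplus_{m,n\ge0}\cO_{m,n}$ is a bigraded domain, so its completion $\hat\cO=\prod_{m,n}\cO_{m,n}$ is a domain. For $u\in\g$, let $x(u)$ and $y(u)$ be the corresponding linear functions on the first and second factor. Let $\eta(u)$ be the derivation by which $u$ acts on the second factor. These operators give a representation on $\hat\cO$ of the Lie algebra
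\[
\ft=\g\otimes\big(\C\varepsilon_1\times\C[\varepsilon_2]\big),\qquad \varepsilon_1^2=\varepsilon_2^2=0,
\]
in which $u\otimes\varepsilon_1$, $u\otimes1$, $u\otimes\varepsilon_2$ act as $x(u)$, $\eta(u)$, $y(u)$.

We now use self-duality. Define $\psi_n\in V_n\otimes\C[\overline{O_2}]_n$ by $(\psi_n,v)=\phi_2(v)$ for $v\in V_n$, and put $\psi=\sum_{n\ge0}\psi_n$. By \eqref{adjoint} and \eqref{left},
\begin{equation}\label{right}
a_n\psi=0\quad(n\ge2\wt a),\qquad u_1\psi=-y(u)\psi,\qquad u_0\psi=-\eta(u)\psi
\end{equation}
for quasi-primary $a$ and $u\in\g$. The first relation passes from $a$ to $L(-1)a$, so it holds for every homogeneous $a$. Define
\[
\Phi:V\to\hat\cO,\qquad \Phi(v)=(\phi_1\otimes1)\big(Y(v,1)\psi\big).
\]
Each bihomogeneous component of $\Phi(v)$ is a finite sum, and $\Phi(\one)$ has constant term $1$.

\begin{lemma}\label{ward}
For $v\in V$, $a\in\mathcal A$ and $u\in\g$ we have
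\begin{align}
&\Phi\Big(\sum_{i\ge0}\binom{2\wt a}{i}a_{i-n}v\Big)=0&&(n\ge2\wt a+2),\label{ward1}\\
&\Phi(u_{-n}v)=\big(\delta_{n,1}x(u)+(-1)^n\eta(u)+(-1)^nn\,y(u)\big)\Phi(v)&&(n\ge1).\label{ward2}
\end{align}
\end{lemma}

\begin{proof}
For $r\ge0$, the Jacobi identity gives the following equality of matrix coefficients:
\begin{align*}
\sum_{i\ge0}\binom riY(a_{i-n}v,1)&=\Res_zz^r(z-1)^{-n}Y(a,z)Y(v,1)\\
&\quad-(-1)^{|a||v|}\Res_zz^r(-1+z)^{-n}Y(v,1)Y(a,z).
\end{align*}
Take $r=2\wt a$ and $n\ge r+2$. The first term on the right involves only modes $a_j$ with $j\le-2$, and the second only modes with $j\ge2\wt a$. So \eqref{ward1} follows from \eqref{left} and \eqref{right}. For \eqref{ward2} take $a=u$ and $r=0$. The first term contributes only for $n=1$. In the second we use $(-1+z)^{-n}=(-1)^n(1+nz+\cdots)$ and \eqref{right}.
\end{proof}

Put $\cM_\Lambda=\Phi(V_\Lambda)$. The operators $x(u),\eta(u),y(u)$ are integral combinations of those in \eqref{ward2} for $n=1,2,3$. So $\cM_\Lambda$ is a module over $\ft_\Lambda$. We give $\cO_{m,n}$ the \emph{charge} $m-n$. Then $x(u),\eta(u),y(u)$ have charges $1,0,-1$.

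\begin{lemma}\label{finite}
For large $\Lambda$, the $U(\ft_\Lambda)$-module $\cM_\Lambda$ is finitely generated and is graded by charge.
\end{lemma}

\begin{proof}
Let $J$ be the ideal of $\gr V_\Lambda$ generated by the symbols of the operators in \eqref{ward1}. The algebra $\gr V_\Lambda/J$ is generated by the finitely many $\bar a_{-n}$ with $n\le2\wt a+1$. Those with $a\notin\mathcal B$ are nilpotent by Lemma \ref{integral} (2), since a nilpotent power series has nilpotent coefficients. So $\gr V_\Lambda/J$ is generated by finitely many monomials $v_1,\dots,v_s$ as a module over the algebra generated by the $\bar u_{-n}$, $u\in\mathcal B$. By Lemma \ref{ward} and induction on the degree, the $\Phi(v_i)$ generate $\cM_\Lambda$ over $U(\ft_\Lambda)$. This remains true when $\Lambda$ is enlarged.

For homogeneous $v$, the component of $\Phi(v)$ of charge $j$ comes from the mode $v_{\wt v-j-1}$. By \eqref{left} and \eqref{right}, only finitely many components are nonzero. Replacing $v$ by $(L(-1)+L(0))v$ multiplies the component of charge $j$ by $j$. Hence all components lie in $\Phi(V)$. For large $\Lambda$ the components of the $\Phi(v_i)$ lie in $\cM_\Lambda$, which is then generated by homogeneous elements.
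\end{proof}

\begin{proposition}\label{exist}
For large $\Lambda$ there are a prime $p\ge M$, a homomorphism $\Lambda\to\F_p$, and a $p$-character $\gamma$ of $V_\F$ with $\gamma(0)\in U_{e_1}(\F)\cap U_{e_2}(\F)$.
\end{proposition}

\begin{proof}
Let $A\subset\cO$ be the $\Lambda$-algebra generated by $x(u)$ and $y(u)$, $u\in\mathcal B$. It is a finitely generated domain. The $A$-module $\cM_\Lambda\subset\hat\cO$ is nonzero and torsion free.

Starting from finitely many generators, filter $\cM_\Lambda$ by the number of operators $\eta(u)$ applied. The associated graded module is finitely generated over $A\otimes_\Lambda S(\g_\Lambda)$. By generic freeness \cite[Theorem 14.4]{E}, there is $0\ne d\in A$ such that all graded pieces become free over $A[d^{-1}]$. Then $\cM_\Lambda[d^{-1}]$ is a nonzero free $A[d^{-1}]$-module.

For $i=1,2$ choose $d_i\in S(\g_\Lambda)$ which vanishes on the complement of $U_{e_i}$ and has $d_i(e_i)\ne0$. After multiplying $d$ by $d_1\otimes d_2$, we choose a homomorphism $A[d^{-1}]\to\F_p$ with $p\ge M$. Such a homomorphism exists: the ring maps to a number field, and infinitely many primes split completely in that field. It restricts to a homomorphism on $\Lambda$ and determines points $\bar x\in U_{e_1}(\F)$ and $\bar y\in U_{e_2}(\F)$. By freeness,
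\begin{equation}\label{fiber}
\cM_\Lambda\otimes_A\F\ne0 .
\end{equation}

The Lie algebra $\ft_\F$ is restricted, with $(u\otimes c)^{[p]}=u^{[p]}\otimes c^p$. Let $Z$ be the central subalgebra of $U(\ft_\F)$ generated by
\[
x(u)^p,\qquad \eta(u)^p-\eta(u^{[p]}),\qquad y(u)^p\qquad(u\in\mathcal B).
\]
We label a point of $\operatorname{Spec}Z$ by the triple $(b_1,b_2,b_3)\in\g_\F^3$ for which these elements take the values $\kappa(b_i,u)^p$. By Lemma \ref{finite}, $\cM_\F=\cM_\Lambda\otimes_\Lambda\F$ is a finitely generated graded $Z$-module. By \eqref{fiber}, its support contains a point $(\bar x,b,\bar y)$. Since it is graded, the support contains $(\tau\bar x,b,\tau^{-1}\bar y)$ for every $\tau\in\F^*$. By Nakayama's lemma, $\cM_\F$ has a nonzero functional on which $Z$ acts through this point. Let $\lambda$ be its pullback along the surjection $V_\F\to\cM_\F$.

By \eqref{ward2}, $u_{-n}$ acts on $\cM_\F$ as $u\otimes c^n$, where $c=(\varepsilon_1,-1-\varepsilon_2)$. Hence, for $u\in\mathcal B$, the operator $\zeta(u_{-n})$ acts as
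\[
\delta_{n,1}x(u)^p+(-1)^n\big(\eta(u)^p-\eta(u^{[p]})\big)+(-1)^nn\,y(u)^p .
\]
So $\lambda$ satisfies \eqref{eigen} with
\[
\gamma(w)=\tau\bar x-\frac{b}{1+w}-\frac{\tau^{-1}\bar y}{(1+w)^2}.
\]
Now $\tau^{-1}\gamma(0)$ is a polynomial in $\tau^{-1}$ with constant term $\bar x$, and $-\tau\gamma(0)$ is a polynomial in $\tau$ with constant term $\bar y$. The sets $U_{e_i}(\F)$ are open and stable under scaling. Therefore $\gamma(0)$ lies in both for all but finitely many $\tau$.
\end{proof}

\subsection{The main theorems}

We can now combine the two propositions.

\begin{theorem}\label{nilpart}
Let $V$ and $\g$ satisfy (H). Then $X_V\cap\cN$ is the closure of a single nilpotent orbit.
\end{theorem}

\begin{proof}
Let $e_1,e_2\in\mathcal E\cap X_V$, and let $\gamma$ be given by Proposition \ref{exist}. By Lemma \ref{opens}, which holds over $\F$ by the choice of $\Lambda$, there is $e\in\mathcal E$ with $e\ge e_1$, $e\ge e_2$ and $\gamma(0)\in U_e(\F)$. By Proposition \ref{support}, $e\in X_V$. Thus any two elements of the finite partially ordered set $\mathcal E\cap X_V$ have an upper bound in it. So this set has a greatest element.
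\end{proof}

The following is the main theorem of this paper.

\begin{theorem}\label{main}
Let $V$ be a simple self-dual quasi-lisse vertex operator superalgebra of CFT type such that $\C[X_V]$ is generated in weight one. Let $\g$ be a Levi subalgebra of the even part of $V_1$. Then $X_V$ is the closure of a nilpotent orbit of $\g$. In particular, $X_V$ is irreducible.
\end{theorem}

\begin{proof}
Let $\fa$ be the even part of $V_1$. Then $X_V$ is a closed Poisson cone in $\fa^*$, and its symplectic leaves are coadjoint orbits. By Lemma \ref{levi}, $X_V\subset\cN\subset\g^*$. So (H) holds, and Theorem \ref{nilpart} applies.
\end{proof}

\subsection{The affine vertex algebras}

The algebra $L_k(\fa)$ is strongly generated in weight one, and is self-dual by Remark \ref{affineselfdual}. So Theorems \ref{nilpart} and \ref{main} give the following.

\begin{corollary}\label{affine}
(1) Let $\fa$ be a finite dimensional Lie superalgebra. If $L_k(\fa)$ is quasi-lisse, then its associated variety is irreducible, and is the closure of a nilpotent orbit of a Levi subalgebra of $\fa_{\bar0}$.

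(2) Let $\g$ be a simple Lie algebra and $k\in\C$. There is a nilpotent orbit $O_k$ with $X_{L_k(\g)}\cap\cN=\overline{O_k}$. If $X_{L_k(\g)}\subset\cN$, then $X_{L_k(\g)}=\overline{O_k}$.
\end{corollary}

We next describe the components which are not nilpotent. Let $\g$ be simple, with normalized invariant form $(\cdot|\cdot)$ and dual Coxeter number $h^\vee$. Let $v=s+n$ be a Jordan decomposition in $\g$, and let $\fz$ be the center of $\g^s$. The \emph{decomposition class} of $v$ is
\[
G\cdot\{s'+n\mid s'\in\fz,\ \g^{s'}=\g^s\}.
\]
It is irreducible and locally closed, of dimension $\dim Gv+\dim\fz$, and there are finitely many such classes \cite{BK,TY}.

\begin{theorem}\label{classes}
Let $k\ne-h^\vee$ and let $V$ be a nonzero quotient of the universal affine vertex operator algebra $V^k(\g)$. Then every irreducible component of $X_V$ is the closure of a decomposition class. Consequently $V$ is quasi-lisse if and only if its conformal vector is nilpotent in $R_V$.
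\end{theorem}

\begin{proof}
We have $R_{V^k(\g)}=\C[\g]$ and $R_V=\C[\g]/I$, where $I$ is the image of the defining ideal of $V$. Let $a\in V^k(\g)$ have $G$-invariant image $P$. Then $a_0$ maps $V^k(\g)$ into $C_2(V^k(\g))$. From $[a_1,b_m]=(a_0b)_{m+1}+(a_1b)_m$ for $m=-2,-1$, we see that $a_1$ induces a derivation $\partial_a$ of $\C[\g]$. It preserves $I$. By skew symmetry, $\partial_a(u)$ is the image of $u_1a$ for $u\in\g$.

Identify the spaces $V^k(\g)$ for all $k$ with $U(w^{-1}\g[w^{-1}])$. The image of $u_1a$ is an affine function of $k$, whose linear coefficient is the derivative of $P$ along $u$, taken with respect to $(\cdot|\cdot)$. By the Feigin--Frenkel theorem \cite{FF}, every invariant $P$ is the image of a vector $a$ which is central at level $-h^\vee$. For this $a$ we get $\partial_a=(k+h^\vee)\grad P$. Thus the vector fields $\grad P$, $P\in\C[\g]^G$, are tangent to every component $Y$ of $X_V$.

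Some decomposition class $D$ contains a dense open subset of $Y$. Let $v=s+n$ be a smooth point of $Y$ in $D$, with $s\in\fh$. The tangent space $T_vY$ contains $[\g,v]$ and all $\grad P(v)$. For an invariant $Q$, the differential $dQ_v$ kills $[\g,v]$, and
\[
dQ_v(\grad P(v))=(\grad Q\,|\grad P)(v)=(\grad Q\,|\grad P)(s),
\]
because this function is invariant. By the Chevalley restriction theorem, the vectors $\grad P(s)$ span the subspace of $\fh$ fixed by the stabilizer of $s$ in the Weyl group. This subspace is $\fz$, and the form is nondegenerate on it. Hence $\dim Y\ge\dim Gv+\dim\fz=\dim D$, and $Y=\overline D$.

The image of the conformal vector is a nonzero multiple of the invariant quadratic form. It vanishes on a decomposition class exactly when $\fz=0$, that is, when the class is a nilpotent orbit. This gives the last assertion.
\end{proof}

We finish with two applications. By \cite{A2}, the Drinfeld--Sokolov reduction of $L_k(\g)$ at a nilpotent element is nonzero exactly when that element lies in $X_{L_k(\g)}$. Its associated variety is then the intersection of $X_{L_k(\g)}$ with the Slodowy slice. By \cite[Theorem 1.1]{R}, $X_{W^\Gamma}=X_W/\Gamma$ whenever $W$ is a simple strongly finitely generated $\Z_{\ge0}$-graded vertex algebra with $W_0=\C\one$ and $\Gamma$ is a finite group of graded automorphisms. Together with Corollary \ref{affine}, these facts give the following.

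\begin{corollary}
Let $\g$ be a simple Lie algebra and suppose that $L_k(\g)$ is quasi-lisse.

(1) There is exactly one nilpotent orbit, namely $O_k$, at which the Drinfeld--Sokolov reduction of $L_k(\g)$ is nonzero and $C_2$-cofinite.

(2) Let $\Gamma$ be a finite group of graded automorphisms of $L_k(\g)^{\otimes n}$, for instance a group of permutations. Then the associated variety of the fixed point subalgebra is the irreducible variety $\overline{O_k}^{\,n}/\Gamma$.
\end{corollary}

\begin{thebibliography}{AM3}
\bibitem[A1]{A1} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, \emph{Math. Z.} \textbf{270} (2012).
\bibitem[A2]{A2} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, \emph{Int. Math. Res. Not.} (2015).
\bibitem[A3]{A3} T. Arakawa, Representation theory of $W$-algebras and Higgs branch conjecture, \emph{Proceedings of the ICM}, Rio de Janeiro, 2018.
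\bibitem[AK]{AK} T. Arakawa and K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, \emph{Progr. Math.} \textbf{326} (2018).
\bibitem[AM1]{AM1} T. Arakawa and A. Moreau, Joseph ideals and lisse minimal $W$-algebras, \emph{J. Inst. Math. Jussieu} \textbf{17} (2018).
\bibitem[AM2]{AM2} T. Arakawa and A. Moreau, Sheets and associated varieties of affine vertex algebras, \emph{Adv. Math.} \textbf{320} (2017).
\bibitem[AM3]{AM3} T. Arakawa and A. Moreau, On the irreducibility of associated varieties of $W$-algebras, \emph{J. Algebra} \textbf{500} (2018).
\bibitem[AW]{AW} T. Arakawa and W. Wang, Modular affine vertex algebras and baby Wakimoto modules, \emph{Proc. Sympos. Pure Math.} \textbf{92} (2016).
\bibitem[BB]{BB} W. Borho and J.-L. Brylinski, Differential operators on homogeneous spaces I, \emph{Invent. Math.} \textbf{69} (1982).
\bibitem[BK]{BK} W. Borho and H. Kraft, \"Uber Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen, \emph{Comment. Math. Helv.} \textbf{54} (1979).
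\bibitem[DXY]{DXY} C. Dong, F. Xu and N. Yu, Permutation orbifolds of vertex operator superalgebra and associative algebras, arXiv:2310.00579.
\bibitem[E]{E} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.
\bibitem[FF]{FF} B. Feigin and E. Frenkel, Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras, \emph{Int. J. Mod. Phys. A} \textbf{7}, Suppl. 1A (1992).
\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, \emph{Mem. Amer. Math. Soc.} \textbf{104} (1993).
\bibitem[GN]{GN} M. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite $W$-algebras, \emph{Comm. Math. Phys.} \textbf{238} (2003).
\bibitem[Ga]{Ga} D. Gaiotto, Asymptotically free $N=2$ theories and irregular conformal blocks, arXiv:0908.0307.
\bibitem[Gi]{Gi} V. Ginzburg, On primitive ideals, \emph{Selecta Math.} \textbf{9} (2003).
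\bibitem[Ja]{Ja} N. Jacobson, \emph{Lie Algebras}, Interscience, 1962.
\bibitem[Jo]{Jo} A. Joseph, On the associated variety of a primitive ideal, \emph{J. Algebra} \textbf{93} (1985).
\bibitem[KMP]{KMP} V. Kac, P. M\"oseneder Frajria and P. Papi, Invariant Hermitian forms on vertex algebras, \emph{Commun. Contemp. Math.} \textbf{24} (2022).
\bibitem[L1]{L1} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, \emph{J. Pure Appl. Algebra} \textbf{96} (1994).
\bibitem[L2]{L2} H. Li, Abelianizing vertex algebras, \emph{Comm. Math. Phys.} \textbf{259} (2005).
\bibitem[N]{N} Y. Namikawa, A characterization of nilpotent orbit closures among symplectic singularities, \emph{Math. Ann.} \textbf{370} (2018).
\bibitem[P]{P} A. Premet, Primitive ideals, non-restricted representations and finite $W$-algebras, \emph{Mosc. Math. J.} \textbf{7} (2007).
\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.
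\bibitem[Ro]{Ro} M. Roitman, Invariant bilinear forms on a vertex algebra, \emph{J. Pure Appl. Algebra} \textbf{194} (2004).
\bibitem[SYZ]{SYZ} P. Shan, W. Yan and Q. Zhao, Cyclotomic level maps and associated varieties of simple affine vertex algebras, preprint, 2025.
\bibitem[Sl]{Sl} P. Slodowy, \emph{Simple Singularities and Simple Algebraic Groups}, Lecture Notes in Math. \textbf{815}, Springer, 1980.
\bibitem[TY]{TY} P. Tauvel and R. Yu, \emph{Lie Algebras and Algebraic Groups}, Springer, 2005.
\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} \textbf{9} (1996).
\end{thebibliography}

\end{document}
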